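\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Roman{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\Pos}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\UU}{\mathcal U}
\newcommand{\D}{\mathscr D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\dds}{\frac{\mathrm d}{\mathrm ds}}
\newcommand{\px}{\partial_x}
\newcommand{\TV}{\mathrm{TV}}
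\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title{The stochastic thin-film diffusion from every positive initial datum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J46, 60H17, 35B65, 76A20}
\keywords{Thin-film equation, singular SPDEs, Dirichlet forms, strong Feller property, De Giorgi--Nash theory}

\begin{document}

\begin{abstract}
Gess, Otto and Sauerbrey constructed the $(1+1)$-dimensional thin-film equation with thermal noise as the diffusion of a Dirichlet form. Their process is determined only outside an unspecified null set of initial data, and its regularity is obtained in equilibrium.

For smooth mobilities, including $h^n$ for every $n\ge0$, we show that exactly one such process starts from every continuous positive profile. It is global in time and has the equilibrium regularity, up to the initial time if the profile has it. Its law at a positive time is a locally H\"older continuous function of the profile with respect to total variation, and converges to the Gibbs measure. For $n>8$ this continuity breaks down at every profile that has a zero.

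The proof carries Nash's continuity argument to infinite dimensions. The role of shrinking balls is played by the Gaussian laws of the equation linearized around its deterministic solution.
\end{abstract}

\maketitle

\section{Motivation}

\subsection{The finite dimensional picture}
Consider on $\R^d$ a probability measure $\mu$ with a smooth positive density and a bounded, measurable, uniformly elliptic matrix field $A$. The Dirichlet form $\int\nabla F\cdot A\nabla F\dd\mu$ determines a semigroup $(T_t)$ on $L^2(\mu)$ and a reversible diffusion. Because $T_tF$ is only an equivalence class of functions, this does not tell us how to start the diffusion from a given point. That question is answered by the theorem of De Giorgi and Nash \cite{Nash}. For bounded $F$, the function $T_tF$ has a locally H\"older continuous version, and evaluating it singles out one process for each starting point.

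The proofs of this theorem use volume doubling and a Sobolev inequality, and their constants deteriorate as $d\to\infty$. We show that its conclusion nevertheless holds for the infinite dimensional Dirichlet form of a fluctuating liquid film.

\subsection{The thin-film diffusion}
Let $O=(0,1)$ and equip
\[
\X=\Bigl\{h\in C(\overline O)\,\Big|\,\int_Oh=1\Bigr\},\qquad \Pos=\{h\in\X\mid \min h>0\}
\]
with the supremum distance. Let $\mu$ be the Gaussian measure on $\X$ with mean $1$ and Cameron--Martin norm $\|\px h\|_{L^2(O)}$. The Gibbs measure of the film is $\mu^+=\mu(\,\cdot\mid\Pos)$. Given a continuous mobility $m\colon(0,\infty)\to(0,\infty)$ with
\begin{equation}\label{e:m}
\inf_{s\ge s_0}m(s)>0\quad\text{for all }s_0>0,\qquad \sup_{s>0}\frac{m(s)}{(1\vee s)^n}<\infty\quad\text{for some }n\ge0,
\end{equation}
Gess, Otto and Sauerbrey \cite{GOS} consider
\begin{equation}\label{e:form}
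\EE(F,F)=\int\int_Om(h)\,\bigl|\px\,\mathrm{diff}|_hF\bigr|^2\dd x\dd\mu^+(h)
\end{equation}
on cylinder functions, that is, on $C_b^1$ functions of finitely many $\int_Ohp^i$ with $p^i\in H^1(O)$. This form gives a meaning to the singular equation
\begin{equation}\label{e:spde}
\partial_th=-\px(m(h)\px^3h)+\px\bigl(\sqrt{2m(h)}\,\dot W\bigr)
\end{equation}
with space-time white noise $\dot W$ and no-flux and Neumann boundary conditions. By \cite[Theorem I]{GOS}, the form is closable, its closure is associated with a diffusion $((h_t),(P_z))$, and $P_{\mu^+}$-almost surely
\begin{equation}\label{e:reg}
h\in C^{\gamma/4,\gamma}([0,T]\times O)\qquad\text{for all }\gamma\in(0,1/2),\ T<\infty.
\end{equation}
We write $(T_t)$ for its semigroup. For a finite measure $\nu=f\mu^+$ we put $\nu T_t=(T_tf)\mu^+$ and $P_\nu=\int P_z\dd\nu(z)$.

\subsection{Starting from a prescribed profile}
As pointed out in \cite[Section 1.3]{GOS}, the laws $P_z$ are determined only outside an exceptional set of $z$. The Lipschitz profiles, among them the flat film $z\equiv1$, form a $\mu^+$-null set, so neither $(T_t)$ nor \eqref{e:reg} gives direct information about them. What the form does determine is $P_\nu$ for $\nu\ll\mu^+$. This suggests the following formulation of the initial value problem.

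\begin{definition}\label{d:sol}
A probability measure on $C([0,\infty);\X)$ is a \emph{thin-film diffusion started from $z\in\X$} if $h_0=z$ almost surely and, for every $s>0$, the law $\nu_s$ of $h_s$ satisfies $\nu_s\ll\mu^+$ and $(h_{s+t})_{t\ge0}$ has the law $P_{\nu_s}$.
\end{definition}

\section{Results and discussion}

\subsection{Well-posedness for every positive profile}
Our first result extends \cite[Theorem I]{GOS} from almost every to every positive continuous initial datum.

\begin{theorem}[Well-posedness \& Regularity]\label{t:main}
Let $m\in C^\infty((0,\infty))$ satisfy \eqref{e:m}. For every $z\in\Pos$ there is exactly one thin-film diffusion $\PP_z$ started from $z$. The map $z\mapsto\PP_z$ is weakly continuous, and $\PP_z=P_z$ for $\mu^+$-a.e.\ $z$. For all $\gamma\in(0,1/2)$ and $0<s<T<\infty$,
\[
h\in C^{\gamma/4,\gamma}([s,T]\times O),\qquad\PP_z\text{-almost surely}.
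\]
If $z\in C^\gamma(O)$, this also holds with $s=0$.
\end{theorem}

Smoothness of $m$ is not required at $0$, so all power laws $h^n$ are covered, as is the Navier slip mobility $h^3+h^2$. The process is not stopped if the film touches the substrate later on. No modulus of continuity is imposed on $z$, although the supremum norm is scaling critical for the deterministic part of \eqref{e:spde}.

\subsection{H\"older continuity in total variation}
Theorem \ref{t:main} rests on the following analogue of the De Giorgi--Nash theorem. We write $\|\nu\|_{\TV}=\sup_A|\nu(A)|$ and denote the law of $h_t$ under $\PP_z$ by $p_t(z,\cdot)$.

\begin{theorem}[Strong Feller property]\label{t:feller}
In the setting of Theorem \ref{t:main}, $(\PP_z)_{z\in\Pos}$ is a Markov family with transition function $(p_t)$, and $p_tF$ is a version of $T_tF$ for every bounded measurable $F$. Each $z_*\in\Pos$ has a neighborhood $\UU$ such that, for some $C_*<\infty$,
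\begin{equation}\label{e:holder}
\|p_t(z,\cdot)-p_t(z',\cdot)\|_{\TV}\le\frac{C_*}{t\wedge1}\|z-z'\|_\infty^\alpha,\qquad z,z'\in\UU,\ t>0.
\end{equation}
The exponent $\alpha>0$ depends only on $m$, $\min z_*$ and $\max z_*$. Moreover, $\|p_t(z,\cdot)-\mu^+\|_{\TV}\to0$ as $t\to\infty$ for every $z\in\Pos$.
\end{theorem}

In particular, $\nu_jT_t\to p_t(z,\cdot)$ in total variation whenever probability measures $\nu_j\ll\mu^+$ converge weakly to $\delta_z$. Thus all ways of randomizing the initial datum lead to the same limit.

\subsection{Profiles with a zero}
For the class of mobilities considered here, the set $\Pos$ in Theorem \ref{t:feller} cannot be enlarged by any further continuous profile.

\begin{theorem}[Necessity of positivity]\label{t:zero}
Let $m(h)=h^n$ with $n>8$, let $t>0$, and let $z\in\X$ with $\min z=0$. There are $z_j\in\Pos$ with $z_j\to z$ such that $\min h_t\to0$ in law under $\PP_{z_j}$. Consequently, $p_t$ has no extension to $z$ that is continuous in total variation.
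\end{theorem}

The exponent $8$ also appears in the study of the large deviation rate functional in \cite{GGKO}. We do not decide whether such an extension exists for $0<n\le8$, nor whether Theorems \ref{t:main} and \ref{t:feller} hold for the merely continuous mobilities admitted in \cite{GOS}. Our uniqueness statement concerns laws and is not pathwise.

\subsection{Comments on the proof}
The following power counting is only a guide. Put $\ell=t^{1/4}$. Let $\bar h$ solve the deterministic thin-film equation with datum $z$, and let $\rho_t$ be the Gaussian law of $\bar h_t+y_t$, where $y$ solves the linearization of \eqref{e:spde} around $\bar h$. This measure satisfies a logarithmic Sobolev inequality with constant of order $t$. It solves the Fokker--Planck equation of \eqref{e:form} up to an additional drift $w$, which is essentially quadratic in $y$. The fluctuation $y$ has size $\ell^{1/2}$ at scale $\ell$, and the flux contains three derivatives. Hence $w$ has size $\ell\cdot\ell^{-3}=t^{-1/2}$.

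In logarithmic time, therefore, both the logarithmic Sobolev constant and the drift are of order one, although about $1/\ell$ modes are out of equilibrium. The drift is not small, so we do not obtain closeness of $\rho_t$ to the true law. Its boundedness is, however, enough for Nash's argument. Two laws comparable to $\rho_t$ acquire a fixed overlap between the times $t$ and $2t$, and iteration gives a H\"older estimate.

\subsection{Earlier work}
For $m\equiv1$, Debussche and Zambotti \cite{DZ} solved the reflected equation for all continuous non-negative data. In that case the noise is additive and the drift is monotone. For \eqref{e:spde} with non-degenerate mobility, Gvalani and Tempelmayr \cite{GT} constructed the renormalized model of a regularity structure. The strong Feller theorem of Hairer and Mattingly \cite{HM} for singular SPDEs requires a differentiable pathwise solution map, which the construction of \cite{GOS} does not provide. On locally compact spaces, Dirichlet forms are commonly combined with elliptic regularity to start the process from explicit points, see \cite{BGS}. In infinite dimensions, the classical Harnack inequality fails already for Ornstein--Uhlenbeck operators \cite{BG}.

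We use several known devices. Comparing a law with an evolving reference measure is the idea of Yau's relative entropy method \cite{Yau}. The three estimates in Section \ref{s:nash} adapt the hypercontractivity argument of Gross \cite{Gross}, the logarithmic estimate of Nash \cite{Nash,FS}, and the exponential weights of Davies \cite{Davies}. For a fixed reference measure, hypercontractivity with drift is studied in \cite{QH}, and exponential decay of positivity preserving semigroups in \cite{Hino}. The deterministic solution is constructed in scale invariant norms, in the spirit of Koch and Lamm \cite{KL}.

\section{Localization near a positive profile}\label{s:loc}

\subsection{Setup and results of this section}
Heights are extended to even $2$-periodic functions. We identify $h\in\X$ with its primitive $X(x)=\int_0^x(h-1)$, which is odd and $2$-periodic. Let $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(O)$, and let $\HH$ be this space, with its elements regarded as odd $2$-periodic functions. The operator $\Lambda=\px^4$ on $\HH$ has eigenvalues $(\pi j)^4$, $j\ge1$, and we call its domain $\HH^4$. In the variable $X$, the measure $\mu$ is centered with covariance $\Lambda^{-1}$, and
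\begin{equation}\label{e:formX}
\EE(F,F)=\int\la m(h)\nabla F,\nabla F\ra\dd\mu^+,
\end{equation}
where $\nabla$ is the gradient in $\HH$. Let $\DD^{1,q}$ be the closure of the cylinder functions under $\|F\|_{L^q(\mu)}+\|\nabla F\|_{L^q(\mu;\HH)}$, and $\DD=\DD^{1,2}$.

Fix $z_*\in\Pos$, and put $I=[\frac12\min z_*,2\max z_*]$ and $m_-=\min_Im$. In Sections \ref{s:loc}--\ref{s:proof}, the constants $c,C>0$ depend only on $m$ and $I$ unless indicated otherwise. A small parameter $\delta\in(0,\frac14\min z_*]$ will be fixed in Section \ref{s:nash} in terms of $m$ and $I$. Until then, $c$ and $C$ are independent of it. We write
\[
\ell=t^{1/4},\qquad |f|_{q,t}=\|f(\ell\,\cdot)\|_{C^q(\R)},\qquad r=15/2.
\]
Further, $\omega_z$ is the modulus of continuity of $z$, and $\varrho_\epsilon$ is a standard even mollifier supported in $[-\epsilon,\epsilon]$.

\begin{lemma}\label{l:det}
There are $\eta\in(0,\delta/4)$, a smooth $\phi\in\Pos$ with $\|\phi-z_*\|_\infty<\eta$, and $t_0\in(0,1]$ with the following property. For $\sigma\in(0,t_0/2)$ and $z\in\UU=\{z\in\X\mid\|z-\phi\|_\infty<\eta\}$, the problem
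\begin{equation}\label{e:det}
\partial_t\bar h+\px(a\px^3\bar h)=0,\qquad\bar h_0=z,\qquad a_t=\begin{cases}m(\phi),&t\le\sigma,\\ m(\bar h_t),&t>\sigma,\end{cases}
\end{equation}
has an $\X$-valued solution on $[0,t_0]$ such that
\begin{gather}
|\bar h_t-\phi|_{r,t}\le\delta/4,\qquad\ell|\px\bar h_t|_{r-1,t}\le C\delta,\qquad|\bar h_t-\bar h'_t|_{r,t}\le C\|z-z'\|_\infty,\label{e:det1}\\
\|\bar h_t-z\|_\infty+\ell|\px\bar h_t|_{r-1,t}\le C\omega_z(\ell).\label{e:det2}
\end{gather}
Here and below, a prime marks the object belonging to a second datum $z'\in\UU$ and the same $\sigma$.
\end{lemma}

The mobility is frozen on $[0,\sigma]$ in order to connect our construction with the $\mu^+$-a.e.\ defined semigroup in Section \ref{s:proof}. Next, put $\chi(s)=(-\delta)\vee s\wedge\delta$ and
\[
\hat m(h)=m(\phi+\chi(h-\phi)),\qquad\Gamma(F)=\la\hat m(h)\nabla F,\nabla F\ra,\qquad\hat\EE(F,F)=\int\Gamma(F)\dd\mu.
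\]
This is a Dirichlet form on $L^2(\mu)$ with domain $\DD$. By \cite[Theorem 3.2 and Section 8.1]{GOS}, it is associated with a diffusion that satisfies \eqref{e:reg} in equilibrium. Its laws, semigroup and generator are denoted by $\hat P_\nu$, $\hat T_t$ and $\hat L$. Let $\BB=\{h\in\X\mid\|h-\phi\|_\infty\le\delta/2\}$.

\begin{lemma}\label{l:loc}
Let $\nu\ll\mu$ be a finite measure carried by $\BB$, and $t>0$. Then $P_\nu$ and $\hat P_\nu$ agree on all events that depend only on $(h_s)_{s\le t}$ and are contained in $\{h_s\in\BB\text{ for all }s\le t\}$.
\end{lemma}

\subsection{The deterministic solution}
\begin{proof}[Proof of Lemma \ref{l:det}]
Given $\eta$, choose $\phi$, and then $t_0$ so small that $t_0^{j/4}\|\px^j\phi\|_\infty\le\eta$ for $1\le j\le j_0$, with $j_0$ a large absolute number. Let $S$ and $\tilde S$ be the semigroups generated by $-\px a_0\px^3$ and $-a_0\px^4$, where $a_0=m(\phi)$. After rescaling time by $t\le t_0$ and space by $\ell$, these operators are uniformly elliptic on $\R$, with coefficients bounded by $C$ in $C^{j_0-1}$. The classical smoothing estimates (see \cite[Chapter 9]{Friedman} and \cite[Chapter 3]{Lunardi}) therefore hold with constants independent of $\phi$:
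\begin{equation}\label{e:smooth}
|S(s)f|_{q',t}+|\tilde S(s)f|_{q',t}\le C_{q,q'}(t/s)^{(q'-q)/4}|f|_{q,t},\qquad0<s\le t,\quad0\le q\le q'\le9.
\end{equation}
The solution of $\partial_t\theta+\px(a_0\px^3\theta)=\px J$ is $\theta_t=S(t)\theta_0+\px\int_0^t\tilde S(t-s)J_s\dd s$. For every $t_1\le t_0$, it satisfies
\begin{equation}\label{e:lin}
\sup_{t\le t_1}|\theta_t|_{r,t}\le C\|\theta_0\|_\infty+C\sup_{t\le t_1}t^{3/4}|J_t|_{r-3,t}.
\end{equation}
Indeed, for the first term and for the integral over $s<t/2$ we use \eqref{e:smooth} with $q=0$. We split the remaining integral at $t-s=\epsilon t$. Up to the factor $Ct\sup_{t/2\le s\le t}|J_s|_{r-3,t}$, one part is bounded by $\epsilon^{1/16}$ in $|\cdot|_{r+3/4,t}$ and the other by $\epsilon^{-1/16}$ in $|\cdot|_{r+5/4,t}$. Since $C^{r+1}=(C^{r+3/4},C^{r+5/4})_{1/2,\infty}$, this gives \eqref{e:lin}.

For $\theta=\bar h-\phi$, problem \eqref{e:det} is this linear equation with
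\[
J(\theta)=-(a-a_0)\px^3\theta-a\px^3\phi.
\]
Write $[\theta]=\sup_{t\le t_0}|\theta_t|_{r,t}$. For $[\theta],[\theta']\le\delta$, the product and composition estimates in H\"older spaces give
\[
\ell^3|J_t(\theta)|_{r-3,t}\le C([\theta]^2+\eta),\qquad\ell^3|J_t(\theta)-J_t(\theta')|_{r-3,t}\le C([\theta]+[\theta']+\eta)[\theta-\theta'].
\]
For small $\eta$ we thus have a contraction on a ball of radius $C\eta\le\delta/4$ among the even, periodic, mean-free functions. Its fixed point satisfies \eqref{e:det1}.

Finally, fix $t$ and put $\tilde\phi=\varrho_\ell*z$. Then $\|z-\tilde\phi\|_\infty+\ell|\px\tilde\phi|_{r-1,t}\le C\omega_z(\ell)$. The function $\tilde\theta=\bar h-\tilde\phi$ solves the linear equation with $J=-(a-a_0)\px^3\tilde\theta-a\px^3\tilde\phi$. We apply \eqref{e:lin} with $t_1=t$ and absorb the first part of $J$, which is possible for small $\eta$. This yields $|\tilde\theta_t|_{r,t}\le C\omega_z(\ell)$ and hence \eqref{e:det2}.
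\end{proof}

\subsection{Comparison of the two diffusions}
\begin{proof}[Proof of Lemma \ref{l:loc}]
We first construct cut-off functions. Bounded Lipschitz functions on $\HH$ lie in $\DD^{1,4}$. Since $\|m(h)\|_\infty\in L^2(\mu^+)$, elements of $\DD^{1,4}$ lie in the domain $\D(\EE)$ and satisfy \eqref{e:formX}. With $f_j=\varrho_{2^{-j}}*(h-\phi)$, the functions $\|f_j\|_\infty$ and $D_j=2^{j/4}\|f_{j+1}-f_j\|_\infty$ are $C4^j$-Lipschitz in $X\in\HH$. As $D_j\le C2^{-j/12}\|h-\phi\|_{C^{1/3}}$, the probability $\mu(D_j>1)$ decays faster than any power of $2^{-j}$. Therefore
\[
R_i=\sum_{j\ge i}(D_j-1)_+\wedge1\longrightarrow0\qquad\text{in }\DD^{1,4}\text{ as }i\to\infty.
\]
Let $\Theta_i=\chi_1(\|f_i\|_\infty)(1-R_i)_+$, where $\chi_1$ is a Lipschitz cut-off equal to $1$ on $[0,\delta/2]$ and to $0$ on $[3\delta/4,\infty)$. If $\Theta_i\ne0$ and $i$ is large, then $\|h-\phi\|_\infty\le3\delta/4+2\sum_{j\ge i}2^{-j/4}<\delta$. On $\BB$ we have $\Theta_i=(1-R_i)_+$.

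Let $\mathcal V$ consist of the elements of $\DD^{1,4}$ that vanish a.e.\ on $\{\|h-\phi\|_\infty\ge\delta\}$. On $\mathcal V$, the two forms and the two squared $L^2$-norms differ only by the factor $\mu(\Pos)$. Hence $\mathcal V$ has the same closure in $\D(\EE)$ and in $\DD$. Let $F$ be a bounded element of either domain that vanishes a.e.\ off $\BB$. Approximating $F$ by uniformly bounded cylinder functions shows that $F\Theta_i$ lies in this closure, and so does $F=\lim_iF(1-R_i)_+$. By truncation, boundedness of $F$ is not needed. Thus the restrictions of the two forms to the functions vanishing a.e.\ off $\BB$ have the same domain and the same semigroup.

These restrictions are the increasing limits, as $j\to\infty$, of the forms perturbed by the potential $j\mathbf 1_{\BB^c}$. An increasing sequence of closed forms has strongly convergent semigroups. The limit is the semigroup of the limiting form, extended by zero on the orthogonal complement of its domain \cite{Simon}. By the Feynman--Kac formula, this limit is the semigroup of the respective process restricted to the event $\{\int_0^t\mathbf 1_{\BB^c}(h_s)\dd s=0\}$. Since $\BB$ is closed and the paths are continuous in $\X$, this is the event in the statement. The Markov property completes the proof.
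\end{proof}

\section{Gaussian reference measures}\label{s:gauss}

\subsection{Setup and result of this section}
Let $z\in\UU$ and $\sigma\in(0,t_0/2)$. The primitive $\bar X$ of $\bar h$ solves $\partial_t\bar X=-a\Lambda\bar X$. Put
\[
b_t=\mathbf 1_{t>\sigma}\,m'(\bar h_t)\px^3\bar h_t,\qquad\A_t=a_t\Lambda+b_t\px,
\]
where $m'$ is the derivative of $m$. Since $a$ is even and $b$ is odd, $\A_t$ preserves oddness. By \eqref{e:det1},
\begin{equation}\label{e:coef}
a_t\ge m_-,\qquad|a_t|_{4,t}\le C,\qquad\ell^3|b_t|_{4,t}\le C\delta.
\end{equation}
As $\sigma>0$, the coefficients are also bounded in $C^4$ on $[0,t_0]$, so that $-\A$ generates an evolution family $U(t,s)$ on $\HH$. Let $\rho_t$ be the law of $\bar X_t+\int_0^tU(t,s)\sqrt{2a_s}\dd W_s$, with $W$ a cylindrical Wiener process on $\HH$. Its covariance is
\[
Q_t=\int_0^tU(t,s)\,2a_s\,U(t,s)^*\dd s.
\]
On the probability space given by $\rho_t$, we write $Y=X-\bar X_t$ and $y=\px Y=h-\bar h_t$.

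\begin{proposition}\label{p:gauss}
If $\delta$ is small enough, the following holds for $t\in[\sigma,t_0]$.
\begin{enumerate}[(i)]
\item $Q_t\le\frac54(\Lambda+c/t)^{-1}$.
\item There is an $\HH$-valued measurable linear function $Z$ of $Y$ such that
\begin{equation}\label{e:ibp}
\int\la\nabla V,k\ra\dd\rho_t=\int V\bigl(\la Z,k\ra+\la Y,\Lambda k\ra\bigr)\dd\rho_t
\end{equation}
for cylinder functions $V$ and $k\in\HH^4$. The even field $y$ and the odd field $\ell^3Z$ both have covariance at most $C(\ell^{-2}-\px^2)^{-1}$.
\item $\rho_t=g_t\mu$ with $0<g_t\in\DD$ and $\nabla g_t=g_t(\Lambda\bar X_t-Z)$. For fixed $\sigma$, the densities $g_t$ are bounded in $L^4(\mu)$.
\item $\|\rho_t-\rho'_t\|_{\TV}\le Ct^{-5/4}\|z-z'\|_\infty^{1/2}$.
\item Let $t>\sigma$ and
\[
w=(\hat m(h)-a_t)(\Lambda\bar X_t-Z)-b_ty.
\]
For every $\lambda\ge1$ there are $\delta_\lambda>0$ and $C_\lambda<\infty$, depending only on $\lambda$, $m$ and $I$, such that $\int\exp(\lambda t\|w\|^2)\dd\rho_t\le C_\lambda$ whenever $\delta\le\delta_\lambda$.
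\end{enumerate}
\end{proposition}

\subsection{Upper bound on the covariance}
\begin{proof}[Proof of Proposition \ref{p:gauss}(i)]
The argument applies to all $t\in(0,t_0]$. For $\varphi\in\HH$, let $\varphi_s=U(t,s)^*\varphi$. Then
\begin{equation}\label{e:back}
\partial_s\varphi_s=\A_s^*\varphi_s=\Lambda(a_s\varphi_s)-\px(b_s\varphi_s),\qquad\la Q_t\varphi,\varphi\ra=2\int_0^t\la a_s\varphi_s,\varphi_s\ra\dd s.
\end{equation}
Put $K_s=(\Lambda+\kappa/s)^{-1}$ with $\kappa=1/(5\max_Im)$. Using $\|\px K_s\|\le(s/\kappa)^{3/4}$ and \eqref{e:coef}, we find for small $\delta$
\begin{equation}\label{e:lyap}
\begin{split}
\dds\la K_s\varphi_s,\varphi_s\ra
&=\frac\kappa{s^2}\|K_s\varphi_s\|^2+2\la a_s\varphi_s,\varphi_s\ra-\frac{2\kappa}s\la K_s\varphi_s,a_s\varphi_s\ra+2\la b_s\px K_s\varphi_s,\varphi_s\ra\\
&\ge2\la a_s\varphi_s,\varphi_s\ra-\kappa\|a_s\varphi_s\|^2-C\delta\|\varphi_s\|^2\ge\tfrac85\la a_s\varphi_s,\varphi_s\ra.
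\end{split}
\end{equation}
Integration gives $Q_t\le\frac54K_t$. In particular, $Q_t$ is of trace class and $\rho_t$ is well defined.
\end{proof}

\subsection{The logarithmic derivative}
\begin{proof}[Proof of Proposition \ref{p:gauss}(ii)]
Fix $t$ and put $\|k\|_{(j)}=\|(1-\ell^2\px^2)^{j/2}k\|$. The Cameron--Martin norm of $\rho_t$ is the minimal control cost \cite[Appendix B]{DPZ},
\begin{equation}\label{e:control}
\|k\|_{Q_t}^2=\inf\Bigl\{\int_0^t\la f_s,f_s/(2a_s)\ra\dd s\,\Big|\,\partial_sk_s+\A_sk_s=f_s,\ k_0=0,\ k_t=k\Bigr\}.
\end{equation}
The path $k_s=(2s/t-1)_+k$ shows that
\begin{equation}\label{e:crude}
\|k\|_{Q_t}\le Ct^{-1/2}\|k\|_{(4)},
\end{equation}
and the same bound holds for $\|k\|_{Q_{t/2}}$. We claim that
\begin{equation}\label{e:score}
\|k-Q_t\Lambda k\|_{Q_t}\le Ct^{-1/2}\|k\|_{(-1)},\qquad k\in\HH^4.
\end{equation}

Let $K=(\Lambda+1/t)^{-1}$ and let $\varphi_s$ solve \eqref{e:back} with $\varphi_t=K^{-1}k$. For $s\in[t/2,t]$ and integers $-5\le j\le0$, we have the G\aa rding inequality
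\[
t\dds\|\varphi_s\|_{(j)}^2\ge c\|\varphi_s\|_{(j+2)}^2-C\|\varphi_s\|_{(j)}^2.
\]
To see this, rescale to $\ell=1$, write $\varphi_s=(1-\px^2)^{-j}\tilde\varphi$, and integrate by parts at most three times in $\la\varphi_s,\A_s\tilde\varphi\ra$. The leading term is $\int a_s|\px^{2-j}\tilde\varphi|^2$, and the others are controlled by \eqref{e:coef} and interpolation. Applying the inequality with $j=-5$ on $[t/2,t]$, and then with $j=-3,-1,0$ on successive subintervals, we obtain
\begin{equation}\label{e:par}
t\|\varphi_{t/2}\|^2+\int_{t/2}^t\|\varphi_s\|_{(-3)}^2\dd s\le Ct\|\varphi_t\|_{(-5)}^2\le Ct^{-1}\|k\|_{(-1)}^2.
\end{equation}
We have $(\partial_s+\A_s)(Q_s\varphi_s)=2a_s\varphi_s$. Since $\Lambda K=1-K/t$, the function $e_s=K\varphi_s-Q_s\varphi_s$ therefore solves $(\partial_s+\A_s)e_s=f_s$ with
\[
f_s=-t^{-1}K(a_s\varphi_s)-t^{-1}a_sK\varphi_s-K\px(b_s\varphi_s)+b_s\px K\varphi_s.
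\]
By \eqref{e:coef} and $\|Kf\|_{(j+4)}\le Ct\|f\|_{(j)}$, we have $\|f_s\|\le C\|\varphi_s\|_{(-3)}$. By \eqref{e:crude} and (i), we also have $\|e_{t/2}\|^2_{Q_{t/2}}\le Ct\|\varphi_{t/2}\|^2$. Concatenating controls in \eqref{e:control} and using \eqref{e:par} gives $\|e_t\|_{Q_t}^2\le Ct^{-1}\|k\|_{(-1)}^2$. Finally, $k-Q_t\Lambda k=e_t+t^{-1}Q_tk$, and $\|t^{-1}Q_tk\|_{Q_t}^2\le Ct^{-1}\|k\|_{(-2)}^2$ by (i). This proves \eqref{e:score}.

Define $\la Z,k\ra$ as the Paley--Wiener functional of $Y$ belonging to $k-Q_t\Lambda k$. By \eqref{e:score}, the covariance of $Z$ is at most $Ct^{-1}(1-\ell^2\px^2)^{-1}$. This is the asserted bound, and it is of trace class. The functional belonging to $Q_t\Lambda k$ is $\la Y,\Lambda k\ra$, so \eqref{e:ibp} is the Gaussian integration by parts formula. The bound for $y=\px Y$ follows from (i).
\end{proof}

\subsection{Densities and dependence on the datum}
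\begin{proof}[Proof of Proposition \ref{p:gauss}(iii) and (iv)]
By (i), the operator $\Sigma=\Lambda^{1/2}Q_t\Lambda^{1/2}$ satisfies $0\le\Sigma\le\frac54$. Taking $k=\Lambda^{-1/2}e$ in \eqref{e:score} gives
\[
|\la(1-\Sigma)e,f\ra|\le Ct^{-1/2}\|\Lambda^{-1/2}e\|\,\la\Sigma f,f\ra^{1/2},\qquad e,f\in\HH.
\]
As $\Lambda^{-1/2}$ is of trace class, $1-\Sigma$ has trace norm at most $Ct^{-1/2}$. Testing with eigenvectors shows that the eigenvalues $\varsigma_i$ of $\Sigma$ lie in $[ct,\frac54]$. By the Feldman--H\'ajek theorem, $\rho_t$ and $\mu$ are equivalent. If $x_i$ are the coordinates of $\Lambda^{1/2}\bar X_t$ in the eigenbasis, then
\[
\int g_t^4\dd\mu=\prod_i\bigl(\varsigma_i^3(4-3\varsigma_i)\bigr)^{-1/2}\exp\Bigl(\frac{6x_i^2}{4-3\varsigma_i}\Bigr),
\]
which is bounded for $t\in[\sigma,t_0]$. Formula \eqref{e:ibp} says that $g_t$ has the weak gradient $g_t(\Lambda\bar X_t-Z)$ with respect to $\mu$. By H\"older's inequality, the latter lies in $L^3(\mu;\HH)$. An $L^2(\mu)$-function with weak gradient in $L^2(\mu;\HH)$ belongs to $\DD$, by the Hermite expansion \cite[Section 7.4]{GOS}. This proves (iii).

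For (iv), let $d=\|z-z'\|_\infty$. By \eqref{e:det1}, $\|(\A_s-\A'_s)K_s\|\le Cd$. Let $\varphi_s$ and $\varphi_s'$ solve the two backward equations with the same final value $\varphi$, and put $\Delta_s=\varphi_s-\varphi'_s$. The computation \eqref{e:lyap} gives
\[
\dds\la K_s\Delta_s,\Delta_s\ra\ge c\|\Delta_s\|^2-Cd\|\Delta_s\|\|\varphi'_s\|.
\]
Since $\Delta_t=0$, we get $\int_0^t\|\Delta_s\|^2\dd s\le Cd^2\int_0^t\|\varphi'_s\|^2\dd s$. By \eqref{e:back} and (i), it follows that $|\la(Q_t-Q'_t)\varphi,\varphi\ra|\le Cd\la\Lambda^{-1}\varphi,\varphi\ra$, that is, $\|\Sigma-\Sigma'\|\le Cd$. Together with the trace bound, this shows that $G=\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}$ has Hilbert--Schmidt norm at most $Ct^{-5/4}d^{1/2}$. We may assume that this is less than $1/2$. The relative entropy of $\rho'_t$ with respect to $\rho_t$ is then
\[
\tfrac12\operatorname{tr}\bigl(G-\log(1+G)\bigr)+\tfrac12\|\bar X_t-\bar X'_t\|_{Q_t}^2\le Ct^{-5/2}d+Ct^{-1}d^2,
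\]
by \eqref{e:crude} and \eqref{e:det1}. Pinsker's inequality gives (iv).
\end{proof}

\subsection{Exponential moments of the drift}
\begin{proof}[Proof of Proposition \ref{p:gauss}(v)]
We have
\[
w=\bigl(\hat m(h)-m(\bar h_t)-m'(\bar h_t)y\bigr)\px^3\bar h_t-\bigl(\hat m(h)-m(\bar h_t)\bigr)Z.
\]
At points where $|y|\le\delta/2$, we have $\hat m(h)=m(\bar h_t+y)$. Hence the first bracket is bounded by $C\min(y^2/\delta,|y|)$, and the second by $C\min(|y|,\delta)$. Since $\ell^3|\px^3\bar h_t|\le C\delta$, it follows that
\[
t^{1/2}\|w\|\le C\Psi,\qquad\Psi=\ell^{-1}\|\min(\zeta^2,\delta\zeta)\|,\qquad\zeta=|y|+\ell^3|Z|.
\]
By (ii), the pointwise variances of $y$ and $\ell^3Z$ are at most $C\ell$. Thus $\int\Psi^2\dd\rho_t\le\ell^{-2}\int\int_O\zeta^4\dd x\dd\rho_t\le C$. Again by (ii), a Cameron--Martin shift of unit norm changes $\zeta$ by at most $C\ell$ in $L^2(O)$. The function $\zeta\mapsto\min(\zeta^2,\delta\zeta)$ is $2\delta$-Lipschitz, so $\Psi$ is $C\delta$-Lipschitz along the Cameron--Martin space. Gaussian concentration gives
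\[
\rho_t(\Psi>C+s)\le\exp(-cs^2/\delta^2),\qquad s>0,
\]
and the claim follows.
\end{proof}

\section{Nash estimates relative to the reference measures}\label{s:nash}

\subsection{Result of this section}
Let $(h_t)_{t\ge\sigma}$ be the diffusion of $\hat\EE$ with law $\rho_\sigma$ at time $\sigma$. Its law at time $t$ is $\hat\nu_t=\rho_\sigma\hat T_{t-\sigma}$. Put $y_t=h_t-\bar h_t=\px Y_t$. Let $\Xi_\gamma$ be the smallest random constant such that, for $s,t\in[\sigma,t_0]$ and $x,x'\in O$,
\[
|y_t(x)|\le\Xi_\gamma t^{\gamma/4},\qquad|y_t(x)-y_s(x')|\le\Xi_\gamma\bigl(|t-s|^{\gamma/4}+|x-x'|^\gamma\bigr).
\]

\begin{proposition}\label{p:nash}
There are $\delta>0$ and $\beta\in(0,1]$, depending only on $m$ and $I$, such that, uniformly in $z\in\UU$ and $\sigma$,
\begin{enumerate}[(i)]
\item $\|\hat\nu_\tau-\rho_s\hat T_{\tau-s}\|_{\TV}\le C(s/\tau)^\beta$ for $\sigma\le s\le\tau\le t_0$;
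\item $\E[\Xi_\gamma^q]\le C_{\gamma,q}$ for $\gamma\in(0,1/2)$ and $q\in[1,\infty)$.
\end{enumerate}
\end{proposition}

\subsection{A differential identity}
Let $\tau\in(\sigma,t_0]$, let $F$ be measurable with values in a compact subinterval of $(0,\infty)$, and put $u_t=\hat T_{\tau-t}F$. For $k\in\HH^4$, set
\[
\psi_t=\la X-\bar X_t,k\ra,\qquad\xi=\la a_tZ-b_ty,k\ra.
\]
Under $\rho_t$, the variable $\xi$ is a centered Gaussian. Its variance is at most $C\|k\|^2/t$, by Proposition \ref{p:gauss}(ii).

\begin{lemma}\label{l:id}
Let $\Phi(t,u)$ be smooth on $[\sigma,\tau]\times(0,\infty)$ and convex in $u$. Then $\int\Phi(t,u_t)e^{\psi_t}\dd\rho_t$ is continuous on $[\sigma,\tau]$ and locally absolutely continuous on $[\sigma,\tau)$, with derivative
\begin{equation}\label{e:id}
\int\Bigl(\partial_t\Phi+\partial_u^2\Phi\,\Gamma(u_t)+\partial_u\Phi\,\la w+\hat m(h)k,\nabla u_t\ra+\Phi\,\xi\Bigr)e^{\psi_t}\dd\rho_t.
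\end{equation}
Moreover, $\int\Gamma(u_t)e^{\psi_t}\dd\rho_t<\infty$ for $t<\tau$.
\end{lemma}

\begin{proof}
The measure $\rho_t$ is the law of the solution of $\mathrm dX=-(a\Lambda X+by)\dd t+\sqrt{2a}\dd W$. Let $V$ be a smooth cylinder function with directions in $\HH^4$. We apply It\^o's formula to $Ve^{\psi_t}$ and treat the second order term by \eqref{e:ibp}. With $G_t=e^{\psi_t}g_t$, this gives
\[
\ddt\int VG_t\dd\mu=\int\bigl(\la v,\nabla V\ra+V\xi\bigr)G_t\dd\mu,\qquad v=-a_t(\Lambda\bar X_t-Z)-b_ty,
\]
where we used $\partial_t\psi_t+\la v,k\ra=\xi$. By Proposition \ref{p:gauss}(iii) and H\"older's inequality, $G_t$ is bounded in $\DD$, and $(\|v\|+|\xi|)G_t$ is bounded in $L^2(\mu)$. So the identity extends to $V\in\DD$, and $t\mapsto G_t$ is Lipschitz in $\DD^*$ and continuous in $L^2(\mu)$.

On $[\sigma,\tau)$, the function $\Phi(t,u_t)$ is locally bounded in $\DD$ and locally Lipschitz in $L^2(\mu)$. It is continuous in $L^2(\mu)$ up to $\tau$. The product rule in the Gelfand triple $\DD\subset L^2(\mu)\subset\DD^*$ therefore applies. The term containing $\partial_tu_t=-\hat Lu_t$ is
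\[
-\int\partial_u\Phi\,\hat Lu_t\,G_t\dd\mu=\int\bigl(\partial_u^2\Phi\,\Gamma(u_t)G_t+\partial_u\Phi\,\la\hat m(h)\nabla u_t,\nabla G_t\ra\bigr)\dd\mu.
\]
To justify this, replace $G_t$ by $G_t\wedge j$ and let $j\to\infty$, using monotone convergence in the first term on the right. For $\Phi=u^2$, this also proves the last assertion. Since $\hat m(h)\nabla\log G_t+v=w+\hat m(h)k$, we arrive at \eqref{e:id}.
\end{proof}

As $Q_t\le Ct$, the Gaussian logarithmic Sobolev and Poincar\'e inequalities \cite{Gross} give
\begin{equation}\label{e:lsi}
\Ent_{\rho_t}(V^2)+\Var_{\rho_t}(V)\le Ct\int\|\nabla V\|^2\dd\rho_t.
\end{equation}
We use them for $V=f(u_t)e^{\psi_t/2}$ with $f$ smooth. Because $g_t\in L^4(\mu)$, such a $V$ lies in the Gaussian Sobolev space of $\rho_t$ for some exponent larger than $1$. Since $V$ and $\nabla V$ are square integrable by Lemma \ref{l:id}, it then lies in the space with exponent $2$ \cite[Proposition 1.5.5]{Nualart}.

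We combine \eqref{e:lsi} with the entropy inequality
\[
\int fV^2\dd\rho_t\le\Ent_{\rho_t}(V^2)+\log\Bigl(\int e^f\dd\rho_t\Bigr)\int V^2\dd\rho_t
\]
for $f=\lambda t\|w\|^2$ and $f=\pm\lambda t\xi$. For $\delta\le\delta_\lambda$, this yields
\[
\int\|w\|^2V^2\dd\rho_t+\Bigl|\int\xi V^2\dd\rho_t\Bigr|\le\frac C\lambda\int\|\nabla V\|^2\dd\rho_t+C_\lambda\bigl(t^{-1}+\|k\|^2\bigr)\int V^2\dd\rho_t.
\]
We now fix $\lambda$ large, and then $\delta$, so that by Young's inequality
\begin{equation}\label{e:bound}
\int\bigl(2\Gamma(V)+2V\la w,\nabla V\ra+(\xi-\la w,k\ra)V^2\bigr)\dd\rho_t\ge m_-\int\|\nabla V\|^2\dd\rho_t-C\bigl(t^{-1}+\|k\|^2\bigr)\int V^2\dd\rho_t.
\end{equation}

\subsection{Estimates on a dyadic time interval}
\begin{lemma}\label{l:three}
Let $\sigma\le t\le\tau\le 2t\wedge t_0$, and let $F\ge0$ be measurable.
\begin{enumerate}[(i)]
\item For a constant $c_1\in(0,1)$ and $q(t)=2+c_1\log(\tau/t)$, we have $\|\hat T_{\tau-t}F\|_{L^{q(t)}(\rho_t)}\le C\|F\|_{L^2(\rho_\tau)}$.
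\item $\int(\hat T_{\tau-t}F)^2e^{\psi_t}\dd\rho_t\le Ce^{C\|k\|^2(\tau-t)}\int F^2e^{\psi_\tau}\dd\rho_\tau$.
\item If $\tau=2t$, $F\le1$ and $\int F\dd\rho_\tau\ge1/2$, then $-\int\log\hat T_tF\dd\rho_t\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii) we may assume, by approximation, that $F$ is as in Lemma \ref{l:id}.

(i) Take $k=0$, $\Phi=u^{q(t)}$ and $V=u_t^{q(t)/2}$. Then $\partial_u^2\Phi\,\Gamma(u_t)\ge2\Gamma(V)$ and $\partial_u\Phi\,\nabla u_t=2V\nabla V$. By \eqref{e:id}, \eqref{e:bound} and \eqref{e:lsi},
\[
\ddt\log\|u_t\|_{L^{q(t)}(\rho_t)}\ge\Bigl(\frac ct-\frac{c_1}{q(t)^2t}\Bigr)\frac{\Ent_{\rho_t}(V^2)}{\int V^2\dd\rho_t}-\frac Ct\ge-\frac Ct,
\]
provided $c_1$ is small. It remains to integrate.

(ii) Take $\Phi=u^2$ and $V=u_te^{\psi_t/2}$, so that $e^{\psi_t/2}\nabla u_t=\nabla V-Vk/2$. Then \eqref{e:id} equals the left-hand side of \eqref{e:bound} minus $\frac12\int\la\hat m(h)k,k\ra V^2\dd\rho_t$. Hence
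\[
\ddt\int V^2\dd\rho_t\ge-C\bigl(t^{-1}+\|k\|^2\bigr)\int V^2\dd\rho_t,
\]
and Gr\"onwall's lemma applies.

(iii) For $\epsilon\in(0,1)$ and $s\in[t,\tau]$, let $u_s=\epsilon+(1-\epsilon)\hat T_{\tau-s}F$ and $H(s)=-\int\log u_s\dd\rho_s$. We use \eqref{e:id} with $k=0$ and $\Phi=-\log u$. Since $\int\|w\|^2\dd\rho_s\le C/s$, Young's inequality and \eqref{e:lsi} give
\begin{equation}\label{e:G}
s\dds H(s)\ge c\Var_{\rho_s}(\log u_s)-C.
\end{equation}
By concavity of the logarithm, $H(\tau)\le\frac12\log(1/\epsilon)$. Dropping the variance in \eqref{e:G} and using Jensen's inequality, we get
\[
\epsilon+\int\hat T_{\tau-s}F\dd\rho_s\ge e^{-H(s)}\ge e^{-C}\sqrt\epsilon.
\]
One small value of $\epsilon$ shows that $\int\hat T_{\tau-s}F\dd\rho_s\ge2c_0$ for a constant $c_0>0$. For every $\epsilon$ we therefore have $\rho_s(u_s\ge c_0)\ge c_0$, and so $\Var_{\rho_s}(\log u_s)\ge c_0(H(s)+\log c_0)_+^2$. By \eqref{e:G}, the derivative of $H$ in the variable $\log(\tau/s)$ is at most $C-c(H-C)_+^2$. This Riccati inequality bounds $H(t)$ independently of $H(\tau)$. We conclude by letting $\epsilon\to0$.
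\end{proof}

\subsection{Loss of memory}
\begin{proof}[Proof of Proposition \ref{p:nash}(i)]
For a probability measure $\nu\ll\mu$, put $N_t(\nu)=\|\mathrm d\nu/\mathrm d\rho_t\|_{L^2(\rho_t)}$. By duality and interpolation between $L^1$ and $L^2$, Lemma \ref{l:three}(i) gives
\[
N_\tau(\nu\hat T_{\tau-t})\le C_1N_t(\nu)\quad\text{for }t\le\tau\le2t,\qquad N_{2t}(\nu\hat T_t)\le C_1N_t(\nu)^\vartheta,
\]
with $\vartheta=2/(2+c_1\log2)<1$, as long as all times lie in $[\sigma,t_0]$. Since $N_\sigma(\hat\nu_\sigma)=1$, iteration yields a constant $R\ge1$ with
\begin{equation}\label{e:L2}
N_t(\hat\nu_t)\le R,\qquad t\in[\sigma,t_0].
\end{equation}
We enlarge $R$ so that $2C_1R^\vartheta\le R$.

Suppose that $N_t(\nu)\le R$ and $\rho_{2t}(A)\ge1/2$. By Lemma \ref{l:three}(iii) and the inequalities of Markov and Cauchy--Schwarz,
\[
\nu(\hat T_t\mathbf 1_A<2\theta_0)\le R\,\bigl(C/|\log(2\theta_0)|\bigr)^{1/2}\le1/2
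\]
for a small constant $\theta_0\in(0,1/2)$. Thus $\nu\hat T_t(A)\ge\theta_0$.

Now let also $N_t(\tilde\nu)\le R$. Applying the preceding bound to a set or its complement, we find $\|\nu\hat T_t-\tilde\nu\hat T_t\|_{\TV}\le1-\theta_0$. The two measures therefore dominate a common measure of mass $\theta_0$. Subtracting it and normalizing, we obtain probability measures $\nu_1,\tilde\nu_1$ with
\[
(\nu-\tilde\nu)\hat T_t=(1-\theta_0)(\nu_1-\tilde\nu_1),\qquad N_{2t}(\nu_1)\vee N_{2t}(\tilde\nu_1)\le2C_1R^\vartheta\le R.
\]
This step can thus be repeated. Starting at time $s$ with $\nu=\hat\nu_s$ and $\tilde\nu=\rho_s$, we perform it $\lfloor\log_2(\tau/s)\rfloor$ times. On the remaining time interval the total variation distance does not increase. This proves the claim with $2^{-\beta}=1-\theta_0$.
\end{proof}

\subsection{Regularity of the fluctuations}
\begin{proof}[Proof of Proposition \ref{p:nash}(ii)]
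Write $\|\cdot\|_{L^q}$ for moments of the process. By \eqref{e:L2}, the Cauchy--Schwarz inequality and Proposition \ref{p:gauss}(ii),
\begin{equation}\label{e:fixed}
\|y_t(x)\|_{L^q}\le C_qt^{1/8},\qquad\|y_t(x)-y_t(x')\|_{L^q}\le C_q|x-x'|^{1/2}.
\end{equation}
Let $t<\tau\le2t$. The Markov property, \eqref{e:L2} and Lemma \ref{l:three}(ii) with $F=e^{-\psi_\tau/2}$ give
\[
\E\exp\bigl(\tfrac12\la Y_t-Y_\tau,k\ra\bigr)=\int e^{\psi_t/2}\,\hat T_{\tau-t}F\dd\hat\nu_t\le Ce^{C\|k\|^2(\tau-t)}.
\]
As $k$ may be multiplied by any real number, $\|\la Y_\tau-Y_t,k\ra\|_{L^q}\le C_q\|k\|(\tau-t)^{1/2}$.

We now argue as in \cite[Proposition 4.4]{GOS}. We have $\varrho_\epsilon*y_t(x)=\la Y_t,k\ra$ for a smooth $k$ with $\|k\|\le C\epsilon^{-3/2}$. Together with \eqref{e:fixed}, this gives
\[
\|y_\tau(x)-y_t(x)\|_{L^q}\le C_q\bigl(\epsilon^{1/2}+\epsilon^{-3/2}(\tau-t)^{1/2}\bigr)\le C_q(\tau-t)^{1/8}
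\]
for $\epsilon=(\tau-t)^{1/4}$. For $\tau>2t$, the same bound follows from \eqref{e:fixed}. These estimates remain valid if we set $y_t=(t/\sigma)y_\sigma$ for $t<\sigma$. Then $y_0=0$, and the Kolmogorov--Chentsov theorem completes the proof.
\end{proof}

\section{The diffusion started from a given profile}\label{s:proof}

\subsection{Construction of the transition function}
In this section we prove Theorems \ref{t:main} and \ref{t:feller}. We first construct the kernels $p_t$, and then the laws $\PP_z$. We display the dependence of $\rho_t$ on $z\in\UU$ and put
\[
\nu_t^{\sigma,z}=(\mathbf 1_\BB\rho_\sigma^z)T_t.
\]
By \eqref{e:det1}, the process of Section \ref{s:nash} stays in $\BB$ during $[\sigma,\tau]$ unless $\Xi_{1/4}\tau^{1/16}>\delta/4$. By Proposition \ref{p:nash}(ii), the latter event has probability at most $C\tau$. Lemma \ref{l:loc} and Proposition \ref{p:nash}(i) therefore give
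\[
\|\nu^{\sigma,z}_{\tau-\sigma}-\rho_s^z\hat T_{\tau-s}\|_{\TV}\le C\tau+C(s/\tau)^\beta,\qquad\sigma\le s\le\tau\le t_0.
\]
If $\|z-z'\|_\infty\le d$ and $t\ge\tau$, Proposition \ref{p:gauss}(iv) then yields
\[
\|\nu_t^{\sigma,z}-\nu_t^{\sigma,z'}\|_{\TV}\le C\bigl(\tau+(s/\tau)^\beta+s^{-5/4}d^{1/2}\bigr).
\]
We choose $s=d^{1/8}$, $\tau=d^{1/16}$ and $\alpha=\beta/16$. With $C_*$ depending also on $t_0$, we obtain
\begin{equation}\label{e:equi}
\|\nu_t^{\sigma,z}-\nu_t^{\sigma,z'}\|_{\TV}\le\frac{C_*d^\alpha}{t\wedge1}\qquad\text{if }\|z-z'\|_\infty\le d\text{ and }\sigma\le d^{1/8}.
\end{equation}
The choice of $\tau$ is admissible when $d^{1/16}\le t\wedge t_0$, and otherwise \eqref{e:equi} is trivial.

Because the mobility was frozen on $[0,\sigma]$, the kernel $z\mapsto\rho_\sigma^z$ is the transition function at time $\sigma$ of
\[
\mathrm dX=-m(\phi)\Lambda X\dd t+\sqrt{2m(\phi)}\dd W.
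\]
This Ornstein--Uhlenbeck process is reversible for $\mu$, and its semigroup is strongly continuous on $L^1(\mu)$. Let $A\subset\UU$ be a set of positive measure contained in the ball of radius $d$ around $z$. Then $\int\rho_\sigma^{z'}\mu(\mathrm dz'\mid A)\to\mu(\,\cdot\mid A)$ in total variation as $\sigma\to0$. Since $A\subset\BB$, averaging \eqref{e:equi} over $z'\in A$ gives
\begin{equation}\label{e:avg}
\limsup_{\sigma\to0}\|\nu_t^{\sigma,z}-\mu(\,\cdot\mid A)T_t\|_{\TV}\le\frac{C_*d^\alpha}{t\wedge1}.
\end{equation}
Every ball has positive $\mu$-measure, so $d$ can be taken arbitrarily small. Hence $\nu_t^{\sigma,z}$ is Cauchy in total variation, and
\begin{equation}\label{e:pt}
p_t(z,\cdot):=\lim_{\sigma\to0}\nu_t^{\sigma,z}=\lim_{d\to0}\mu\bigl(\,\cdot\mid\|h-z\|_\infty<d\bigr)T_t.
\end{equation}
The last expression does not involve the localization. As $z_*$ was arbitrary, \eqref{e:pt} defines a probability measure $p_t(z,\cdot)\ll\mu^+$ for every $z\in\Pos$, and $p_s(z,\cdot)T_t=p_{s+t}(z,\cdot)$. Letting $\sigma\to0$ in \eqref{e:equi} proves \eqref{e:holder}.

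Let $0\le F\le1$ be measurable. Since $A$ is arbitrary in \eqref{e:avg}, we have $|T_tF-p_tF(z)|\le C_*d^\alpha/(t\wedge1)$ a.e.\ on each small ball of radius $d$ around $z$. By separability and the continuity of $p_tF$, it follows that $T_tF=p_tF$ a.e. In particular, $(p_t)$ is a Markov transition function on $\Pos$.

\subsection{Existence and regularity}
The laws $P_{p_s(z,\cdot)}$, shifted to $[s,\infty)$, are consistent. They define a law $\PP_z$ on $C((0,\infty);\X)$ that is Markov with transition function $(p_t)$. Since $P_{p_s(z,\cdot)}\ll P_{\mu^+}$, the regularity on $[s,T]$ follows from \eqref{e:reg}.

To treat the initial time, fix $\gamma\in(0,1/2)$ and $M\ge1$. Choose $\tau\le t_0/2$ with $M(2\tau)^{\gamma/4}\le\delta/4$. On $\{\Xi_\gamma\le M\}$, the process of Section \ref{s:nash} stays in $\BB$ during $[\sigma,2\tau]$. We shift time by $\sigma$ and use Lemma \ref{l:loc} and \eqref{e:det2}. For $\sigma\le s<\tau$, the measure $P_{\mathbf 1_\BB\rho_\sigma^z}$ then gives mass at least $1-C_\gamma/M$ to the event
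\begin{equation}\label{e:start}
\|h_t-z\|_\infty\le C\omega_z\bigl((2t)^{1/4}\bigr)+M(2t)^{\gamma/4}\qquad\text{for all }t\in[s,\tau].
\end{equation}
If $z\in C^\gamma$, then \eqref{e:det} and \eqref{e:det2} give $|\bar h_t-z|+\ell|\px\bar h_t|+\ell^4|\partial_t\bar h_t|\le C_z\ell^\gamma$. So $\bar h$ is bounded in $C^{\gamma/4,\gamma}$, uniformly in $\sigma$. In this case we may add to \eqref{e:start} a bound on the $C^{\gamma/4,\gamma}([s,\tau]\times O)$-norm of $h$ that is independent of $s$ and $\sigma$.

By \eqref{e:pt}, the law of $(h_t)_{t\ge s}$ under $P_{\mathbf 1_\BB\rho_\sigma^z}$ converges in total variation to its law under $\PP_z$. We let $\sigma\to0$, then $s\to0$, and then $M\to\infty$. This shows that $h_t\to z$ uniformly as $t\to0$, $\PP_z$-almost surely. If $z\in C^\gamma$, it also gives the H\"older regularity up to $t=0$. Thus $\PP_z$ is a thin-film diffusion started from $z$, with the regularity stated in Theorem \ref{t:main}.

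If $z_j\to z$, the functions $z_j$ are equicontinuous. By \eqref{e:start}, $\sup_{t\le s}\|h_t-h_s\|_\infty\to0$ in $\PP_{z_j}$-probability as $s\to0$, uniformly in large $j$. For fixed $s$, the laws of $(h_{t\vee s})_{t\ge0}$ converge in total variation by \eqref{e:holder}. Hence $\PP_{z_j}\to\PP_z$ weakly. Finally, $p_tF=T_tF$ a.e.\ implies that $\PP_z$ and $P_z$ have the same finite dimensional distributions at rational times for $\mu^+$-a.e.\ $z$, so they coincide for $\mu^+$-a.e.\ $z$.

\subsection{Uniqueness and convergence to equilibrium}
Consider any thin-film diffusion started from $z\in\Pos$, with marginals $\nu_s$. As $s\to0$, we have $\nu_s\to\delta_z$ and $\nu_{s+t}\to\nu_t$ weakly. On the other hand, by \eqref{e:holder},
\[
\nu_{s+t}=\nu_sT_t=\int p_t(z',\cdot)\dd\nu_s(z')\longrightarrow p_t(z,\cdot).
\]
Hence $\nu_t=p_t(z,\cdot)$ for all $t>0$. By Definition \ref{d:sol}, this determines the law.

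If $T_1\mathbf 1_A=\mathbf 1_A$, then $p_1(\cdot,A)$ is continuous and takes only the values $0$ and $1$ on a dense subset of the convex set $\Pos$. It is therefore constant, and $\mu^+(A)\in\{0,1\}$. So the symmetric Markov semigroup $(T_t)$ is ergodic. By the spectral theorem, $T_tf\to\int f\dd\mu^+$ in $L^2(\mu^+)$ for $f\in L^2(\mu^+)$, and by density the same holds in $L^1(\mu^+)$. Taking for $f$ the density of $p_1(z,\cdot)$ completes the proofs of Theorems \ref{t:main} and \ref{t:feller}.\qed

\section{Loss of continuity at profiles with a zero}

\subsection{Result of this section}
Let $m(h)=h^n$ with $n>8$, and fix $t>0$. Constants may now depend on everything except $\epsilon$. Theorem \ref{t:zero} follows from the next estimate and a polynomial lower bound on the measure of nearly ruptured profiles.

\begin{lemma}\label{l:stuck}
For every $q<\infty$, $P_{\mu^+}(\min h_0<\epsilon,\ \min h_t>3\epsilon)\le C_q\epsilon^q$ for all $\epsilon\in(0,1)$.
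\end{lemma}

\begin{proof}
Let $\kappa=(n-8)/4$ and, in this proof, $\ell=\epsilon^{2+\kappa}$. The $C^\gamma$-norms with $\gamma<1/2$ have all moments under $\mu^+$, so $\|\omega_h(2\ell)\|_{L^q(\mu^+)}\le C_q\epsilon^{1+\kappa/4}$. Consider
\[
F(h)=3\wedge\min_{x\in\ell\mathbb Z\cap\overline O}\epsilon^{-1}\varrho_\ell*h(x)\in\D(\EE).
\]
If $\varrho_\ell*h(x)\le3\epsilon$, then $h\le3\epsilon+\omega_h(2\ell)$ on $[x-\ell,x+\ell]$. Hence
\[
\la m(h)\nabla F,\nabla F\ra\le C\epsilon^{-2}\ell^{-3}(3\epsilon+\omega_h(2\ell))^n.
\]
The $L^q(\mu^+)$-norm of the right-hand side is at most $C_q\epsilon^{n-8-3\kappa}=C_q\epsilon^\kappa$.

By the Lyons--Zheng decomposition (see \cite[Appendix A.2]{GOS}), $F(h_t)-F(h_0)$ is, under $P_{\mu^+}$, half the difference of a forward and a backward martingale. Both have quadratic variation $2\int_0^t\la m(h_s)\nabla F(h_s),\nabla F(h_s)\ra\dd s$. The Burkholder--Davis--Gundy inequality thus gives $E_{\mu^+}|F(h_t)-F(h_0)|^{2q}\le C_q\epsilon^{\kappa q}$. On the event in question, $F(h_t)=3$, while $F(h_0)\le2$ unless $\omega_{h_0}(2\ell)>\epsilon$. Markov's inequality concludes the proof.
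\end{proof}

\subsection{Proof of Theorem \ref{t:zero}}
Choose a smooth $\phi\in\X$ with $\|\phi-z\|_\infty<1/2$, and put $k=1-\phi$. For $s\in(0,1)$ we have $\min(z+sk)\ge s/2$ and $\min(z-sk)\le-s/2$. Let $\epsilon<s/4$ and
\[
A_\epsilon=\bigl\{h\in\X\,\big|\,\|h-z\|_\infty\le s(1+\|k\|_\infty),\ 0<\min h<\epsilon\bigr\}.
\]
If $\|h-z\|_\infty<s/4$, the Lipschitz function $\theta\mapsto\min(h+\theta k)$ crosses $(0,\epsilon)$ as $\theta$ runs through $[-s,s]$. By Fubini's theorem, $\int_{-s}^s\mu(A_\epsilon-\theta k)\dd\theta\ge c\epsilon$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give $\mu(A_\epsilon-\theta k)\le C\mu(A_\epsilon)^{1/2}$. Hence $\mu^+(A_\epsilon)\ge c\epsilon^2$.

By Lemma \ref{l:stuck}, the $\mu^+$-average of $p_t(\,\cdot\,,\{\min h>3\epsilon\})$ over $A_\epsilon$ tends to $0$ with $\epsilon$. Letting also $s\to0$, we find $z_j\in\Pos$ with $z_j\to z$, and $\epsilon_j\to0$, such that $p_t(z_j,\{\min h>3\epsilon_j\})\to0$. This is the first assertion. A limit of $p_t(z_j,\cdot)$ in total variation would give mass $1$ to $\Pos$, but mass $0$ to $\{\min h>\epsilon\}$ for every $\epsilon>0$, which is impossible.\qed

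\begin{thebibliography}{99}

\bibitem{BG} {\sc R.~F. Bass and M.~Gordina}, {\em Harnack inequalities in infinite dimensions}, J. Funct. Anal., 263 (2012), pp.~3707--3740.

\bibitem{BGS} {\sc B.~Baur, M.~Grothaus, and P.~Stilgenbauer}, {\em Construction of $\mathcal L^p$-strong Feller processes via Dirichlet forms and applications to elliptic diffusions}, Potential Anal., 38 (2013), pp.~1233--1258.

\bibitem{DPZ} {\sc G.~Da~Prato and J.~Zabczyk}, {\em Stochastic equations in infinite dimensions}, Cambridge University Press, second~ed., 2014.

\bibitem{Davies} {\sc E.~B. Davies}, {\em Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math., 109 (1987), pp.~319--333.

\bibitem{DZ} {\sc A.~Debussche and L.~Zambotti}, {\em Conservative stochastic Cahn--Hilliard equation with reflection}, Ann. Probab., 35 (2007), pp.~1706--1739.

\bibitem{FS} {\sc E.~B. Fabes and D.~W. Stroock}, {\em A new proof of Moser's parabolic Harnack inequality using the old ideas of Nash}, Arch. Rational Mech. Anal., 96 (1986), pp.~327--338.

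\bibitem{Friedman} {\sc A.~Friedman}, {\em Partial differential equations of parabolic type}, Prentice-Hall, 1964.

\bibitem{GGKO} {\sc B.~Gess, R.~S. Gvalani, F.~Kunick, and F.~Otto}, {\em Thermodynamically consistent and positivity-preserving discretization of the thin-film equation with thermal noise}, Math. Comp., 92 (2023), pp.~1931--1976.

\bibitem{GOS} {\sc B.~Gess, F.~Otto, and M.~Sauerbrey}, {\em Dirichlet form approach to stochastic thin-film equations}, arXiv:2610.42086, 2026.

\bibitem{Gross} {\sc L.~Gross}, {\em Logarithmic Sobolev inequalities}, Amer. J. Math., 97 (1975), pp.~1061--1083.

\bibitem{GT} {\sc R.~S. Gvalani and M.~Tempelmayr}, {\em Stochastic estimates for the thin-film equation with thermal noise}, Commun. Math. Phys., 407 (2026), no.~189.

\bibitem{HM} {\sc M.~Hairer and J.~Mattingly}, {\em The strong Feller property for singular stochastic PDEs}, Ann. Inst. Henri Poincar\'e Probab. Stat., 54 (2018), pp.~1314--1340.

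\bibitem{Hino} {\sc M.~Hino}, {\em Exponential decay of positivity preserving semigroups on $L^p$}, Osaka J. Math., 37 (2000), pp.~603--624.

\bibitem{KL} {\sc H.~Koch and T.~Lamm}, {\em Geometric flows with rough initial data}, Asian J. Math., 16 (2012), pp.~209--235.

\bibitem{Lunardi} {\sc A.~Lunardi}, {\em Analytic semigroups and optimal regularity in parabolic problems}, Birkh\"auser, 1995.

\bibitem{Nash} {\sc J.~Nash}, {\em Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math., 80 (1958), pp.~931--954.

\bibitem{Nualart} {\sc D.~Nualart}, {\em The Malliavin calculus and related topics}, Springer, second~ed., 2006.

\bibitem{QH} {\sc Z.~Qian and S.-W. He}, {\em On the hypercontractivity of Ornstein--Uhlenbeck semigroups with drift}, S\'eminaire de Probabilit\'es, 29 (1995), pp.~202--217.

\bibitem{Simon} {\sc B.~Simon}, {\em A canonical decomposition for quadratic forms with applications to monotone convergence theorems}, J. Funct. Anal., 28 (1978), pp.~377--385.

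\bibitem{Yau} {\sc H.-T. Yau}, {\em Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys., 22 (1991), pp.~63--80.

\end{thebibliography}
\end{document}
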